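\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\dX}{\mathbb X}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\mathrm d}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\MLS}{\mathrm{MLS}}
\newcommand{\tmix}{\mathrm{t}_{\textsc{mix}}}
\newcommand{\wmix}{\mathrm{w}_{\textsc{mix}}}
\newcommand{\dtv}{\mathrm{d}_{\textsc{tv}}}
\newcommand{\eps}{\varepsilon}

\title{Loss of memory implies cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

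\begin{document}
\maketitle

\begin{abstract}
Pedrotti and Salez bounded the mixing window of a Markov process by $\frac{3}{2\gamma_\star}\log\frac1\eps$, where $\gamma_\star$ is the worst Poincar\'e constant met along the evolution. We strengthen their theorem in three ways. First, the factor $\frac3{2\gamma_\star}$ can be lowered to $\frac1{\gamma_\star}+\frac1{2\gamma}$, where $\gamma\ge\gamma_\star$ is the equilibrium Poincar\'e constant, and this is optimal. Second, the local Poincar\'e inequality can be weakened to a decay of correlations in time, a version of which is also necessary. Third, for Glauber dynamics on graphs of polynomial growth, no out-of-equilibrium hypothesis is needed: the window is controlled by the modified log-Sobolev constants of the conditional Gibbs measures. Consequently, strong spatial mixing implies cutoff with a bounded window for lattice spin systems, monotone or not. This covers the planar Potts model at every $\beta<\beta_c$, whereas for $q\ge3$ cutoff was known only for small $\beta$.
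\end{abstract}

\section{Introduction}

Let $(X_t)$ be a Markov process on a measurable space $\dX$, in discrete or continuous time, with transition kernels $(P_t)$ and invariant law $\pi$. We write $\mu_t$ for the law of $X_t$ and $d(t):=\dtv(\mu_t,\pi)$. Our only standing assumption is that $d(t)\to0$. The mixing time and the width of the mixing window are
\[
\tmix(\eps):=\inf\{t\ge0\colon d(t)\le\eps\},\qquad \wmix(\eps):=\tmix(\eps)-\tmix(1-\eps).
\]
A sequence of such processes has a \emph{cutoff} if $\wmix(\eps)=o(\tmix(\eps))$ for every $\eps\in(0,1/2)$. See \cite{Sal} for background.

In continuous time, let $L$ be the generator and $\Gamma f:=\frac12L(f^2)-fLf$ the carr\'e du champ. Let $\gamma(\mu)$ be the best constant in the inequality $\gamma(\mu)\Var_\mu(f)\le\mu(\Gamma f)$, and set
\[
\gamma:=\gamma(\pi),\qquad \gamma_\star:=\inf_{t>0}\gamma(\mu_t)\ \le\ \gamma .
\]
Peres suggested that the \emph{product condition} $\gamma\,\tmix\to\infty$ should force a cutoff. This fails in general, although it holds for birth-and-death chains \cite{DLP}, walks on trees \cite{BHP}, non-negatively curved diffusions \cite{SalD} and sparse abelian walks \cite{BHS}. Pedrotti and Salez \cite[Theorem 1]{PS} found a general substitute: for $0<\eps\le1/2$,
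\begin{equation}\label{eq:PS}
\wmix(\eps)\ \le\ \frac{3}{2\gamma_\star}\log\frac1\eps .
\end{equation}
They assume that $\mu_t\ll\pi$ for $t>0$ and that a suitable dense algebra of test functions exists. We call such processes \emph{regular}; finite irreducible chains are regular.

Three questions arise. Is \eqref{eq:PS} the best possible estimate? How much of its hypothesis is needed? And since $\mu_t$ is rarely explicit, can that hypothesis be deduced from properties of $\pi$? In \cite{PS} it is verified through positive Bakry--\'Emery curvature, which for spin systems is a high-temperature requirement.

Lattice spin systems are the natural test for the last question. Under strong spatial mixing, their Glauber dynamics have long been known to satisfy uniform log-Sobolev inequalities \cite{SZ,MO}. Cutoff is less well understood. Lubetzky and Sly proved it for the Ising model on tori, eventually for all $\beta<\beta_c$ and with a bounded window \cite{LS13,LS16}. For non-monotone systems they needed a coalescing grand coupling, which they verified at high enough temperature, and obtained a window $O(\log\log n)$ \cite{LS14}. Sly and Yang \cite{SY} recently obtained a bounded window and its location for the Potts model, again for small $\beta$. Our aim is to answer the first two questions in general, and the third for spin systems in the whole strong spatial mixing regime.

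\section{Main results}

Write $\sd_\mu:=\sqrt{\Var_\mu}$. Let $\rho_\mu(s)\in[0,1]$ be the least constant such that
\[
\sd_\mu(P_sf)\ \le\ \rho_\mu(s)\,\sd_{\mu P_s}(f)\qquad\text{for all bounded measurable }f.
\]
This is the maximal correlation \cite{Ren} between $X_0$ and $X_s$ when $X_0\sim\mu$. We measure the \emph{memory} of the process by
\[
\rho_\star(s):=\sup_{t\ge0}\rho_{\mu_t}(s).
\]
Clearly $\rho_\star(s+u)\le\rho_\star(s)\rho_\star(u)$, and letting $t\to\infty$ gives $\rho_\pi\le\rho_\star$. For regular processes,
\begin{equation}\label{eq:rhogamma}
\rho_\star(s)\le e^{-\gamma_\star s},\qquad \rho_\pi(s)\le e^{-\gamma s}.
\end{equation}
This is the variance estimate in the proof of \cite[Lemma 1]{PS}, which comes from Gr\"onwall's lemma and the identity
\begin{equation}\label{eq:derivative}
\frac{\dd}{\dd s}\Var_{\mu_s}(P_{T-s}f)=2\mu_s(\Gamma P_{T-s}f).
\end{equation}
(The value $t=0$ is covered because $\rho_{\mu_0}(s)\le\rho_{\mu_h}(s-h)$ for $0<h<s$.) Our first result uses only $\rho_\star$, so it needs neither a generator nor any regularity.

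\begin{theorem}[Loss of memory implies cutoff]\label{th:main}
Let $t,s,u\ge0$ with $d(t)<1$, and put $\delta:=\rho_\star(s)^2\,\frac{d(t)}{1-d(t)}$. Then
\begin{equation}\label{eq:main}
d(t+s)\le\sqrt{\frac{\delta}{1+\delta}}\qquad\text{and}\qquad d(t+s+u)\le\delta+\rho_\pi(u)\sqrt\delta .
\end{equation}
In particular, if $\rho_\star(s)^2\le a$ for some $s>0$ and $a\in(0,1)$, then for $0<\eps\le1/2$,
\begin{equation}\label{eq:window}
\wmix(\eps)\ \le\ s\left\lceil\frac{3\log(1/\eps)}{\log(1/a)}\right\rceil .
\end{equation}
\end{theorem}

\begin{corollary}[Sharp window]\label{co:sharp}
Whenever \eqref{eq:rhogamma} holds, we have for $0<\eps\le1/2$,
\[
\wmix(\eps)\ \le\ \min\left\{\frac1{2\gamma_\star}\log\frac{(1-\eps)(1-\eps^2)}{\eps^3},\ \ \Big(\frac1{\gamma_\star}+\frac1{2\gamma}\Big)\log\frac2\eps\right\}.
\]
\end{corollary}

The first bound is smaller than \eqref{eq:PS} for every $\eps$. The second lowers the leading constant as soon as $\gamma>\gamma_\star$, and it is optimal up to an additive constant.

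\begin{proposition}[Optimality]\label{pr:optimal}
Let $0<\gamma_0<\gamma_1$. There is $C<\infty$ such that, for every small $\eps$, some Markov process with deterministic initial state satisfies $\gamma_\star\ge\gamma_0$, $\gamma\ge\gamma_1$ and
\[
\wmix(\eps)\ \ge\ \Big(\frac1{\gamma_0}+\frac1{2\gamma_1}\Big)\log\frac1\eps-C .
\]
\end{proposition}

These examples are piecewise deterministic and do not satisfy $\mu_t\ll\pi$. We make no optimality claim within smaller classes, such as finite reversible chains. The next example shows that the hypothesis of Theorem \ref{th:main} is strictly weaker than that of \eqref{eq:PS}.

\begin{example}[Degenerate noise]
Take $n$ independent copies of the diffusion $\dd q=p\,\dd t$, $\dd p=-(q+p)\,\dd t+\sqrt2\,\dd W$, with deterministic initial state. Since $\Gamma$ vanishes on functions of the positions, $\gamma=\gamma_\star=0$. Let $M$ be the drift matrix of one copy and $\Sigma_t\uparrow I$ its covariance at time $t$. For Gaussian vectors, the maximal correlation is attained by linear functions, so for $s\ge1$,
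\[
\rho_{\mu_t}(s)=\|\Sigma_{t+s}^{-1/2}e^{sM}\Sigma_t^{1/2}\|\le\|\Sigma_1^{-1/2}\|\,\|e^{sM}\|.
\]
The right side does not depend on $n$ and vanishes as $s\to\infty$. Hence $\wmix(\eps)=O(\log\frac1\eps)$.
\end{example}

If memory is tested only on events, and only at the mixing time, then its loss is exactly what the product condition lacks. This elementary statement may be compared with the hitting-time characterization in \cite{BHP}.

\begin{proposition}[Converse]\label{pr:converse}
Consider finite irreducible chains in continuous time, with $\gamma\,\tmix(\eps)\to\infty$ for every $\eps\in(0,1)$. Cutoff occurs if and only if, for all $\eps,\eta\in(0,1)$,
\[
\sup_{A\subset\dX}\Var\Big(\PP\big(X_{(1+\eta)\tau}\in A\mid X_\tau\big)\Big)\longrightarrow0,\qquad\text{where }\tau:=\tmix(\eps).
\]
\end{proposition}

We now turn to spin systems. Let $G=(V,E)$ be a finite graph of maximum degree at most $\Delta$, with balls $B(v,k)$ and growth function $\cV(k):=\max_v|B(v,k)|$. Let $\mathbb S$ be a finite set, and let $\pi$ be a probability measure on $\mathbb S^V$ proportional to a product of non-negative weights, each depending on the spins of a clique. Let $\dX$ be its support; hard constraints are allowed. We assume \emph{bounded marginals}: every probability of the form $\pi(x_v=\sigma\mid x_U=\xi)$ is either $0$ or at least $b$, for some $b\in(0,1)$.

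For $A\subset V$, let $\pi_A$ be the kernel which resamples the spins in $A$ conditionally on the others. The Glauber dynamics has generator $L=\sum_{v\in V}(\pi_v-I)$, and is assumed irreducible. Let $P^A_t$ be the semigroup in which only the sites of $A$ are updated, and let
\[
H_A(\nu):=H(\nu\,|\,\nu\pi_A),
\]
where $H(\cdot|\cdot)$ is relative entropy. We say that $A$ \emph{has rate $\alpha$} if $H_A(\nu P_t^A)\le e^{-\alpha t}H_A(\nu)$ for all $t\ge0$ and all laws $\nu$ on $\dX$. This is the modified log-Sobolev inequality for the Gibbs measure in $A$, under every boundary condition. Our hypothesis concerns equilibrium measures only:
\begin{quote}
$\MLS(\alpha,\ell,R)$: each ball of radius $R$ can be covered by disjoint sets of diameter at most $\ell$, called \emph{cells}, such that every union of these cells has rate $\alpha$.
\end{quote}

\begin{theorem}[Removing the out-of-equilibrium hypothesis]\label{th:spin}
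Suppose that $\cV(k)\le Kk^D$ for all $k\ge1$. There is $C=C(K,D,b,\ell)$ with the following property. If $\alpha\in(0,1/2]$ and $\MLS(\alpha,\ell,\frac C\alpha\log\frac1\alpha)$ holds, then from every deterministic initial state,
\[
\wmix(\eps)\le\frac C\alpha\log\frac1{\alpha\eps}\quad(0<\eps\le1/2),\qquad\text{and}\qquad\gamma_\star\ge\alpha^{C/\alpha}.
\]
\end{theorem}

Thus cutoff occurs whenever $\tmix\gg\frac1\alpha\log\frac1\alpha$. For small $\alpha$, the window bound is far better than what \eqref{eq:PS} would give from our bound on $\gamma_\star$. This is where Theorem \ref{th:main} is needed.

Consider now a translation-invariant nearest-neighbor system on $\dZ^D$, with $|\mathbb S|\ge2$ and bounded potentials. Call a finite union of cubes $L_0y+\{0,\dots,L_0-1\}^D$, $y\in\dZ^D$, a \emph{block region}. The system has \emph{strong spatial mixing} if, for some $L_0$ and $c_1,c_2>0$, the following holds for every block region $\Lambda$ and every $U\subset\Lambda$: changing the boundary condition at one site $v$ multiplies the probability of any configuration on $U$ by a factor within $1\pm c_1e^{-c_2\dist(v,U)}$.

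\begin{corollary}[Strong spatial mixing implies cutoff]\label{co:ssm}
Assume strong spatial mixing. Let $V$ be a large torus $(\dZ/n\dZ)^D$, or a block region with any boundary condition. Then $\gamma_\star$ is bounded below, uniformly in $V$, the boundary condition and the deterministic initial state. The worst-case mixing time exhibits cutoff as $|V|\to\infty$, with window $O(\log\frac1\eps)$.

This applies to the ferromagnetic $q$-state Potts model in dimension two, for all $q\ge2$ and all $\beta<\beta_c=\log(1+\sqrt q)$.
\end{corollary}

\begin{remark}[Scope]
For fixed $\alpha$, Proposition \ref{pr:reverse} below shows that subexponential growth, or even a small enough exponential growth rate, suffices for a bounded window and a positive lower bound on $\gamma_\star$. We do not know whether the growth assumption can be dropped, nor whether the conditional measures can be replaced with $\pi$ alone. In particular, the high-temperature results of \cite{PS} on arbitrary bounded-degree graphs are not contained in Theorem \ref{th:spin}. Unlike \cite{LS16,SY}, we do not locate the cutoff.
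\end{remark}

\section{Proofs}

We start with a bound on total variation in terms of means and variances, due to Nishiyama \cite{Nis}. The proof below uses the same interpolating measure as \cite{PS}.

\begin{lemma}[Means and variances]\label{lm:means}
If $a:=\dtv(\mu,\pi)<1$ and $g$ is bounded, then
\[
|\mu(g)-\pi(g)|\le\sqrt{\frac a{1-a}}\,\big(\sd_\mu(g)+\sd_\pi(g)\big).
\]
\end{lemma}
\begin{proof}
Let $\nu:=(\mu\wedge\pi)/(1-a)$. Its density $\varphi$ with respect to $\mu$ has mean $1$ and is at most $1/(1-a)$, so $\Var_\mu(\varphi)\le a/(1-a)$. Hence $|\nu(g)-\mu(g)|=|\Cov_\mu(\varphi,g)|\le\sqrt{a/(1-a)}\,\sd_\mu(g)$. The same holds with $\pi$ in place of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $\mu:=\mu_{t+s}$. Lemma \ref{lm:means}, applied to $\mu_t$ and $P_sh$, gives for every bounded $h$
\begin{equation}\label{eq:key}
|\mu(h)-\pi(h)|\le\sqrt\delta\,\big(\sd_\mu(h)+\sd_\pi(h)\big).
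\end{equation}
Take $h=\mathbf 1_A$, and let $p:=\mu(A)$, $q:=\pi(A)$. By Cauchy--Schwarz,
\[
\sqrt p\sqrt{1-p}+\sqrt{1-q}\sqrt q\le\sqrt{(p+1-q)(1-p+q)}=\sqrt{1-(p-q)^2}.
\]
Thus $(p-q)^2\le\delta(1-(p-q)^2)$, which is the first inequality in \eqref{eq:main}.

Next, let $g:=P_u\mathbf 1_A$ and $h:=(g-\pi(g))^2$. Since $0\le h\le1$, the variance of $h$ is at most its mean under any law. So \eqref{eq:key} yields $\sqrt{\mu(h)}\le\sqrt{\pi(h)}+\sqrt\delta$, whence $\sd_\mu(g)\le\sd_\pi(g)+\sqrt\delta$. Applying \eqref{eq:key} to $g$, and using $2\,\sd_\pi(g)\le\rho_\pi(u)$, proves the second inequality.

Finally, if $d(t)\le1-\eps$ then $d(t+ks)^2\le a^k/\eps$ for each integer $k\ge 1$. This is at most $\eps^2$ once $a^k\le\eps^3$, which gives \eqref{eq:window}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:sharp}]
If $d(t)\le1-\eps$, then $\delta\le e^{-2\gamma_\star s}(1-\eps)/\eps$. For the first bound, choose $s$ so that this equals $\eps^2/(1-\eps^2)$. For the second, take $s=\frac1{\gamma_\star}\log\frac2\eps$ and $u=\frac1{2\gamma}\log\frac2\eps$, so that $\delta\le\eps/2$ and $\rho_\pi(u)\le\sqrt{\eps/2}$.
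\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:optimal}]
Let $c:=2\gamma_1$. On $[0,\infty)$, consider the process which moves towards $0$ at unit speed, and jumps from $0$ at rate $c$ to an exponential position of rate $c$. Its invariant law is $\pi=\frac12\delta_0+\frac12ce^{-cx}\dd x$. With $Q:=\pi((f-f(0))^2)$, we have $\pi(\Gamma f)=\gamma_1Q\ge\gamma_1\Var_\pi(f)$, so $\gamma\ge\gamma_1$.

Fix $\eta\in(0,1)$ with $(1-\eta)\gamma_1\ge(1+3\eta)\gamma_0$, and let $\eps<\eta/6$. Start the process at the origin of a second half-line, the \emph{clock}, along which it advances at unit speed until it jumps to $[0,\infty)$. Let $m=m(t)$ be the probability of having left the clock by time $t$, and let $f_c$ be the value of $f$ at the clock position $t$.

Up to the time $T$ at which $m(T)=1-3\eps$, let the jump occur at rate $2\gamma_0(m+\eps)$, with destination law $\pi$. Then $d(t)=1-m$, and
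\begin{align*}
\Var_{\mu_t}(f)&=m\Var_\pi(f)+m(1-m)(f_c-\pi(f))^2,\\
\mu_t(\Gamma f)&=m\,\pi(\Gamma f)+\gamma_0(m+\eps)(1-m)\,\pi((f-f_c)^2).
\end{align*}
Hence $\gamma(\mu_t)\ge\gamma_0$. Solving $m'=2\gamma_0(m+\eps)(1-m)$ gives $T-\tmix(1-\eps)=\frac1{\gamma_0}\log\frac1\eps-O(1)$.

After time $T$, let the jump occur at rate $4\gamma_0$, with destination law $\pi':=\pi(\cdot\mid x>z)$, where $z:=\frac1c\log\frac\eta{6\eps}$. Since $\pi'\le\frac\eta{3\eps}\pi$, the restriction of $\mu_t$ to $[0,\infty)$ lies between $(1-\eta)\pi$ and $(1+\eta)\pi$. Put $Q':=(1-m)\,\pi'((f-f_c)^2)$. As $1-m\le3\eps$, we have $(1-m)(f_c-f(0))^2\le2Q'+2\eta Q$. Therefore
\[
\Var_{\mu_t}(f)\le(1+3\eta)Q+2Q',\qquad \mu_t(\Gamma f)\ge(1-\eta)\gamma_1Q+2\gamma_0Q',
\]
and again $\gamma(\mu_t)\ge\gamma_0$. The mass which leaves the clock after $T$ cannot reach $0$ before $T+z$. Until then $\mu_t(\{0\})=(1-3\eps)/2$, so $d(t)>\eps$. Thus $\tmix(\eps)\ge T+z$.
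\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:converse}]
Let $\sigma(s):=\sup_A\sd_{\mu_\tau}(P_s\mathbf 1_A)$; the condition is that $\sigma(\eta\tau)\to0$. By Lemma \ref{lm:means},
\[
d(\tau+s)\le\sqrt{\eps/(1-\eps)}\,(\sigma(s)+e^{-\gamma s}).
\]
So the condition gives $d((1+\eta)\tau)\to0$ for all $\eps,\eta$, which is cutoff. Conversely, for $g:=P_s\mathbf 1_A$,
\[
\Var_{\mu_\tau}(P_sg)\le\Var_{\mu_{\tau+s}}(g)\le\mu_{\tau+s}\big((g-\pi(g))^2\big)\le e^{-2\gamma s}+d(\tau+s).
\]
Under cutoff, the right side vanishes for $s=\eta\tau/2$.
\end{proof}

We now prepare the proof of Theorem \ref{th:spin}. The first step reduces memory to a reverse local Poincar\'e inequality at a single time. Non-negative curvature gives such an inequality with $\theta=1/r$ \cite{BGL}. The lemma says that any strict improvement on this value forces exponential loss of memory.

\begin{lemma}[One time scale suffices]\label{lm:scale}
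Consider a finite continuous-time chain with deterministic initial state. If $2\Gamma P_rf\le\theta\,(P_r(f^2)-(P_rf)^2)$ for all $f$, then $\rho_\star(r)^2\le r\theta$.
\end{lemma}
\begin{proof}
Fix $t\ge0$ and $f$. Put $T:=t+r$ and $g(s):=\Var_{\mu_s}(P_{T-s}f)$. Then $g(0)=0$, and $g$ is non-decreasing by \eqref{eq:derivative}. For $s\le t$, the hypothesis applied to $P_{t-s}f$ gives $g'(s)\le\theta(g(s+r)-g(s))$. Integrating,
\[
g(t)\le\theta\left(\int_t^{t+r}g-\int_0^rg\right)\le r\theta\,g(T).\qedhere
\]
\end{proof}

From now on, $C$ denotes constants depending only on $(\Delta,b,\ell)$, unless otherwise stated. We use the graphical construction. Let $\omega$ be a unit-intensity Poisson process on $V\times(0,\infty)\times[0,1]$, whose points we call \emph{rings}. A ring $(v,t,u)$ applies at time $t$ a map $F_{v,u}\colon\dX\to\dX$. This map sets the spin at $v$ to a function of $u$ and of the neighboring spins, in such a way that $F_{v,u}(x)\sim\pi_v(x,\cdot)$ for uniform $u$. Maps at distinct non-adjacent sites commute. Write $X^x_t=X^x_t(\omega)$ for the process started at $x$, and $\omega_A$ for the rings at sites of $A$.

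Fix $r\ge1$ and $\alpha\le1$, and set
\[
\lambda:=(e(\Delta+1))^{\ell+1},\qquad R:=\lceil(e\lambda+\ell+1)r\rceil,\qquad\Lambda_k=\Lambda_k(i):=B(i,kR).
\]
The next lemma shows that the spins near $i$ reach equilibrium \emph{conditionally} on all other spins and on all distant rings. Localized entropy estimates go back to Holley and Stroock \cite{HoS}. Here we absorb the boundary terms by letting the region grow, one cell at a time.

\begin{lemma}[Conditional relaxation]\label{lm:relax}
Assume $\MLS(\alpha,\ell,2R)$, and fix $i\in V$ and $x\in\dX$. Let $\nu_t$ be the conditional law of $X_t^x$ given $\omega_{V\setminus\Lambda_2}$. Then almost surely,
\[
H_{\Lambda_1}(\nu_r)\le C\,\cV(3R)^2e^{-\alpha r}.
\]
\end{lemma}
\begin{proof}
Let $\partial A$ be the outer vertex boundary of $A$. We use three properties of $H_A$.
\begin{enumerate}
\item[(a)] $H_A$ is convex and continuous, and $0\le H_A\le|A|\log(1/b)$.
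\item[(b)] If $A\subset A'$, then $H_{A'}(\nu)=H_A(\nu)+H_{A'}(\nu\pi_A)$.
\item[(c)] If $v\notin A\cup\partial A$, then applying $\pi_v$ or $F_{v,u}$ does not increase $H_A$.
\end{enumerate}
Property (a) follows from joint convexity of relative entropy, bounded marginals, and the identity $H_A(\nu)=H(\nu|\pi)-H(\nu\pi_A|\pi)$, which also gives (b). Property (c) is the data processing inequality, since these operations commute with $\pi_A$.

Cover $\Lambda_2$ with cells, keeping only those that meet it. Below, $A$ ranges over their unions, so $A\subset\Lambda_3$ and
\[
\phi(t,A):=H_A(\nu_t)\le M:=\cV(3R)\log(1/b).
\]
Call $A$ \emph{inner} if $A\subset B(i,2R-1)$. In that case $\partial A\subset\Lambda_2$, and we write $Q_v$ for the cell containing $v\in\partial A$.

Let $A$ be inner. By (c), $\phi(\cdot,A)$ does not jump upwards at the fixed times of the rings outside $\Lambda_2$. Between those times, we decompose $\nu_{t+h}$ according to the rings in $(t,t+h]$. With probability $e^{-h|\Lambda_2\setminus A|}$ there is none in $\Lambda_2\setminus A$, and the law is $\nu_tP_h^A$. For each $v\in\Lambda_2\setminus A$, with probability $h+O(h^2)$ there is a single ring, located at $v$, and the law is $\nu_t\pi_v$. All other cases have total probability $O(h^2)$. Since $A$ has rate $\alpha$, (a) bounds the upper right derivative:
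\[
\partial_t^+\phi(t,A)\le-\alpha\phi(t,A)+\sum_{v\in\Lambda_2\setminus A}\big(H_A(\nu_t\pi_v)-H_A(\nu_t)\big).
\]
Terms with $v\notin\partial A$ are non-positive by (c). For $v\in\partial A$, two uses of (b) give $H_A(\nu_t\pi_v)\le H_{A\cup Q_v}(\nu_t\pi_v)\le H_{A\cup Q_v}(\nu_t)$. Hence
\begin{equation}\label{eq:growth}
\partial_t^+\phi(t,A)\le-\alpha\phi(t,A)+\sum_{v\in\partial A}\big(\phi(t,A\cup Q_v)-\phi(t,A)\big).
\end{equation}

We compare $\phi$ with
\[
\psi(t,A):=M\left(e^{-\alpha t}+e^{\lambda t-2R}\,\Psi(A)\right),\qquad\Psi(A):=\sum_{w\in A}e^{\dist(i,w)}.
\]
Each $w\in A$ has at most $\Delta$ neighbors $v\in\partial A$. Each corresponding cell $Q_v$ has at most $(\Delta+1)^\ell$ sites, all within distance $\ell+1$ of $w$. Thus $\sum_{v\in\partial A}\Psi(Q_v)\le\lambda\Psi(A)$, and $\psi$ satisfies \eqref{eq:growth} with the inequality reversed. Moreover $\psi\ge M$ at $t=0$, and $\psi>M$ when $A$ is not inner.

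So whenever $\max_A(\phi-\psi)$ is non-negative, it is attained only at inner sets, where $\partial_t^+(\phi-\psi)\le0$ by \eqref{eq:growth}. The positive part of this maximum is therefore non-increasing, and $\phi\le\psi$ at all times.

Finally, let $A$ be the union of the cells meeting $\Lambda_1$. Then $H_{\Lambda_1}\le H_A$ by (b), and $\Psi(A)\le\cV(3R)e^{R+\ell}$. Since $\lambda r-R+\ell\le-r$, the claim follows.
\end{proof}

Next, we trade a change of one initial spin for a local change of measure on the rings. Merely inserting an early ring would give a density that is not square integrable, so we first delay another ring to make room.

\begin{lemma}[Absorbing a flip]\label{lm:flip}
Let $i\in V$ and $x,y\in\dX$ with $\pi_i(x,y)>0$. There is a random modification $\omega^*$ of $\omega$, equal to $\omega$ outside $B(i,2)$, such that $X_t^x(\omega^*)=X_t^y(\omega)$ for all $t\ge1$. Its law has a density $Z$ with respect to that of $\omega$, which depends only on $\omega_{B(i,2)}$ and satisfies $\EE[Z^{5/2}]\le C$.
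\end{lemma}
\begin{proof}
Let $\tau$ be the time of the first ring in $B(i,1)$, and $\tau'$ the time of the next ring in $B(i,2)$, both capped at $1$. Put $\bar\tau:=(\tau+\tau')/2$. If $\tau<1$, move the ring at time $\tau$ to time $\bar\tau$. Call the result $\omega^\circ$. Now add a ring at $i$, with time uniform in $(0,\bar\tau)$ and mark uniform in $U:=\{u\colon F_{i,u}(x)=y\}$. This defines $\omega^*$.

The moved ring overtakes only rings outside $B(i,2)$, which commute with it. The added ring is preceded only by rings outside $B(i,1)$, so it may be performed first, turning $x$ into $y$. This proves $X_t^x(\omega^*)=X_t^y(\omega)$ for $t\ge1$.

Fix the ordered list of sites of the rings in $B(i,2)$ before time $1$. The map $\omega\mapsto\omega^\circ$ preserves this list, and acts on the ring times as an injective affine map with Jacobian $1/2$ or $1$. Hence the law of $\omega^\circ$ has density at most $2$. The added ring is the first ring of $\omega^*$ in $B(i,1)$, so it can be identified from $\omega^*$. By the Mecke formula \cite[Theorem 4.1]{LP}, the law of $\omega^*$ thus has a density $Z$ with $Z(\omega^*)\le2/(|U|\bar\tau)\le2/(b\bar\tau)$.

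For $s\le1/2$, the event $\bar\tau<s$ requires two rings in $B(i,2)$ before time $2s$, so it has probability at most $Cs^2$. Therefore $\EE[Z(\omega)^{5/2}]=\EE[Z(\omega^*)^{3/2}]\le C\,\EE[\bar\tau^{-3/2}]\le C$.
\end{proof}

We can now prove the hypothesis of Lemma \ref{lm:scale}. As in \cite{LS13,LS14}, finite speed of propagation is used to extract a product structure. Lemma \ref{lm:relax} takes the place of the coalescence of a grand coupling.

\begin{proposition}[Reverse Poincar\'e inequality]\label{pr:reverse}
If $\MLS(\alpha,\ell,2R)$ holds, then for all $f$,
\[
2\Gamma P_rf\ \le\ C\,\cV(8R)^2e^{-\alpha r/6}\big(P_r(f^2)-(P_rf)^2\big).
\]
\end{proposition}
\begin{proof}
Fix $x$ and $f$. For each $i$, choose $y_i$ in the support of $\pi_i(x,\cdot)$ maximizing $|P_rf(y_i)-P_rf(x)|$. Let $Z_i$ be the density given by Lemma \ref{lm:flip} for $y=y_i$. With $Y:=f(X_r^x)$, we get
\begin{equation}\label{eq:sum}
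2\Gamma P_rf(x)\le\sum_{i\in V}\big(P_rf(y_i)-P_rf(x)\big)^2=\sum_{i\in V}\EE[(Z_i-1)Y]^2 .
\end{equation}

\emph{Step 1: finite speed of propagation.} A \emph{chain} is a sequence of rings at increasing times in $[0,r]$ and at successively adjacent sites. Call $i$ \emph{good} if $\Lambda_4(i)$ contains no chain of $R$ rings, and \emph{bad} otherwise. Since $R\ge e^2\Delta r$,
\begin{equation}\label{eq:bad}
\PP(i\text{ is bad})\le\cV(4R)\frac{(\Delta r)^R}{R!}\le\cV(4R)e^{-R}.
\end{equation}
The spin $X_r^x(v)$ can be computed backwards. If there is no ring at $v$, read $x_v$. Otherwise take the last one, and compute recursively the neighboring spins just before it. The result depends only on the rings and initial spins at the visited sites. Each visited site other than $v$ is adjacent to the start of a chain ending at $v$. So, if $i$ is good:
\begin{enumerate}
\item[(i)] for $v\in\Lambda_3$, the recursion stays in $\Lambda_4$;
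\item[(ii)] for $v\notin\Lambda_3$, it avoids $\Lambda_2$;
\item[(iii)] for $v\notin\Lambda_1$, it avoids $i$.
\end{enumerate}
Indeed, a violation would produce a chain with more than $R$ rings. Its last $R$ rings in case (i), or its first $R$ rings in cases (ii) and (iii), would lie in $\Lambda_4$.

\emph{Step 2: orthogonality.} Define a random variable $O_i$ which records whether $i$ is good, together with
\[
\big(X_r^x|_{\Lambda_3},\ \omega_{\Lambda_4\setminus\Lambda_2}\big)\ \text{ if $i$ is good},\qquad\omega_{\Lambda_4}\ \text{ if $i$ is bad}.
\]
By (i), $O_i$ is a function of $\omega_{\Lambda_4(i)}$. Set $S_i:=\EE[Z_i-1\mid O_i]$.

Let $J\subset V$ have pairwise distances greater than $8R$, so that the balls $\Lambda_4(i)$, $i\in J$, are disjoint. Let $\mathcal O$ be the $\sigma$-field generated by $(O_i)_{i\in J}$ and by the rings outside these balls. Then $X_r^x$ is $\mathcal O$-measurable. Indeed, if $v\in\Lambda_3(i)$ for some good $i\in J$, its spin is recorded in $O_i$. Otherwise, by (ii), its recursion avoids $\Lambda_2(i)$ for every good $i\in J$, and all the rings outside those sets are recorded in $\mathcal O$.

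By independence, $\EE[Z_i-1\mid\mathcal O]=S_i$ for $i\in J$, so $\EE[(Z_i-1)Y]=\EE[S_iY]$. The variables $(S_i)_{i\in J}$ are independent and centered. Bessel's inequality gives
\[
\sum_{i\in J}\EE[S_iY]^2\le\max_i\|S_i\|_2^2\,\Var(Y).
\]
A greedy coloring partitions $V$ into at most $\cV(8R)$ such sets $J$. So \eqref{eq:sum} becomes
\begin{equation}\label{eq:bessel}
2\Gamma P_rf(x)\le\cV(8R)\max_i\|S_i\|_2^2\,\Var(Y).
\end{equation}

\emph{Step 3: $S_i$ is small.} Fix $i$, and let $y=y_i$ and $\omega^*$ be as in Lemma \ref{lm:flip}. The quantity $\frac12\|S_i\|_1$ is the total variation distance between the laws of $O_i(\omega)$ and $O_i(\omega^*)$. When $i$ is good, $O_i$ is a fixed function of the pair $(X_r^x,\omega_{V\setminus\Lambda_2})$. Evaluated at $\omega^*$, this pair equals $(X_r^y(\omega),\omega_{V\setminus\Lambda_2})$. Let $\nu^x,\nu^y$ be the conditional laws of $X_r^x,X_r^y$ given $\omega_{V\setminus\Lambda_2}$. Then
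\[
\tfrac12\|S_i\|_1\le\PP(i\text{ is bad})+\EE[Z_i\mathbf 1_{i\text{ is bad}}]+\EE\,\dtv(\nu^x,\nu^y).
\]
By Cauchy--Schwarz and \eqref{eq:bad}, the first two terms are at most $C\cV(4R)e^{-R/2}$. For the third, Pinsker's inequality gives
\[
\dtv(\nu^x,\nu^y)\le\sqrt{H_{\Lambda_1}(\nu^x)}+\sqrt{H_{\Lambda_1}(\nu^y)}+\dtv(\nu^x\pi_{\Lambda_1},\nu^y\pi_{\Lambda_1}).
\]
The law $\nu\pi_{\Lambda_1}$ depends only on the marginal of $\nu$ outside $\Lambda_1$. By (iii), $X_r^x$ and $X_r^y$ agree there when $i$ is good. So the last term has expectation at most $\PP(i\text{ is bad})$. Using Lemma \ref{lm:relax} for the other two, we obtain $\|S_i\|_1\le C\cV(4R)e^{-\alpha r/2}$.

Finally, $\|S_i\|_{5/2}\le\|Z_i-1\|_{5/2}\le C$, and H\"older's inequality yields
\[
\|S_i\|_2^2\le\|S_i\|_1^{1/3}\|S_i\|_{5/2}^{5/3}\le C\cV(4R)e^{-\alpha r/6}.
\]
Inserting this in \eqref{eq:bessel} completes the proof.
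\end{proof}

To return from memory to $\gamma_\star$, a crude negative bound on curvature is enough.

\begin{lemma}[Short times]\label{lm:short}
For all $s\ge0$ and all $f$, we have $P_s(f^2)-(P_sf)^2\le2s\,e^{4(\Delta+1)s}P_s\Gamma f$.
\end{lemma}
\begin{proof}
Let $L_v:=\pi_v-I$, with carr\'e du champ $\Gamma_v$. Then $\Gamma_2f:=\frac12L\Gamma f-\Gamma(f,Lf)=\sum_{v,w}T_{vw}$, where
\[
T_{vw}:=\tfrac12L_v\Gamma_wf-\Gamma_w(f,L_vf).
\]
If $\dist(v,w)\ge2$, commutation gives $T_{vw}=\frac12\int_0^1\Gamma_v(f\circ F_{w,u}-f)\,\dd u\ge0$. If $\dist(v,w)\le1$, we use the inequalities $\Gamma_w(f,h)\le\Gamma_wf+\frac14\Gamma_wh$, $\ \Gamma_wh\le\pi_w(h^2)+h^2$ and $(L_vf)^2\le2\Gamma_vf$ to get
\[
T_{vw}\ge\tfrac12(\pi_v\Gamma_wf-\pi_w\Gamma_vf)-\tfrac32\Gamma_wf-\tfrac12\Gamma_vf .
\]
The bracket cancels when summed over ordered pairs, so $\Gamma_2f\ge-2(\Delta+1)\Gamma f$. The Bakry--\'Emery argument \cite{BGL} turns this into $\Gamma P_uf\le e^{4(\Delta+1)u}P_u\Gamma f$. We conclude with the identity $P_s(f^2)-(P_sf)^2=2\int_0^sP_{s-u}\Gamma P_uf\,\dd u$.
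\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spin}]
Constants may now depend on $(K,D,b,\ell)$; note that we may take $\Delta\le K$. Lemma \ref{lm:scale} and Proposition \ref{pr:reverse} give
\[
\rho_\star(r)^2\le C_1r^{2D+1}e^{-\alpha r/6},
\]
provided $r\ge1$ and $\MLS(\alpha,\ell,C_1r)$ holds. Take $r:=\frac{C_2}\alpha\log\frac1\alpha$, with $C_2$ so large that the right side is at most $\alpha$ for all $\alpha\le1/2$. Then \eqref{eq:window} gives $\wmix(\eps)\le\frac{C_2}\alpha(\log\frac1\alpha+3\log\frac1\eps)$.

For $t\ge r$, the law of total variance, the bound $\rho_\star(r)^2\le1/2$ and Lemma \ref{lm:short} give
\[
\Var_{\mu_t}(f)\le\tfrac12\Var_{\mu_t}(f)+2re^{4(\Delta+1)r}\mu_t(\Gamma f).
\]
For $t<r$, Lemma \ref{lm:short} applies directly. Hence $1/\gamma_\star\le4re^{4(\Delta+1)r}\le\alpha^{-C/\alpha}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:ssm}]
By \cite[Corollary 2.4]{CP}, which extends \cite{SZ,MO}, strong spatial mixing provides $\alpha>0$ such that every block region has rate $\alpha$. We may assume $\alpha\le1/2$, and we use the cubes as cells, with $\ell=DL_0$. On a block region, $\MLS(\alpha,\ell,R)$ then holds for all $R$. On a torus it holds for any fixed $R$ once $n$ is large, because the torus is locally isomorphic to $\dZ^D$. Marginals are bounded because the potentials are. Theorem \ref{th:spin} therefore bounds $1/\gamma_\star$ and the window, uniformly in the initial state. The same window bound follows for the worst-case mixing time.

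It remains to check that the worst-case mixing time diverges. This is known \cite{HaS}, and can be seen directly. For $g:=\mathbf 1_{\{x_v=\sigma\}}$ we have $\pi(\Gamma g)\le\Var_\pi(g)$, so reversibility and Jensen's inequality give $\Cov_\pi(g,P_tg)\ge e^{-t}\Var_\pi(g)$. Let $N_x(y):=|\{v\colon y_v=x_v\}|$. Summing over $v$ and $\sigma$,
\[
\sum_x\pi(x)\big(P_tN_x(x)-\pi(N_x)\big)\ge b|V|e^{-t}.
\]
On the other hand $\Gamma N_x\le|V|/2$, so $N_x$ has variance $O(|V|)$ under both $\pi$ and $P_t(x,\cdot)$. If $d(t)\le1/2$ from every initial state, Lemma \ref{lm:means} bounds the left side by $O(\sqrt{|V|})$. Hence $t\ge\frac12\log|V|-O(1)$.

Finally, the planar Potts model has strong spatial mixing for all $\beta<\beta_c$ by \cite{MOS,Ale,BD}; see \cite[Section 2.3]{CP}.
\end{proof}

\end{document}
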